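# Maximal Independent Set in Optimal Parallel Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the randomized parallel time complexity of finding a maximal independent set (MIS) on the CRCW PRAM. Our algorithm has $O(\log n/\log\log n)$ depth with high probability (whp) and $O(n+m)$ expected work. To our knowledge, it is the first to improve on the $O(\log n)$ depth of Luby and of Alon, Babai and Itai (1986). A reduction from parity shows that no algorithm with polynomially many processors is asymptotically faster.

With a factor $n^{o(1)}$ more work, we compute the lexicographically first MIS for a random order in the same depth, although its dependence depth can be $\Theta(\log n)$. We also maintain this set under batches of $b$ edge updates, with $b\cdot n^{o(1)}$ expected work and the same optimal depth.

The analysis gives each vertex a weight that accounts for both the branching and the length of its dependencies. A supermartingale shows that all weights are polynomial. Each constant-time round of the algorithm then divides every weight by $\log^{\Omega(1)}n$.

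## 1 Introduction

A maximal independent set of a graph is a set of pairwise non-adjacent vertices to which no vertex can be added. The sequential greedy algorithm scans the vertices in an order $\pi$ and takes each vertex that has no neighbor already taken. Its output is the lexicographically first MIS (LFMIS). When $\pi$ is uniformly random, we call it the R-LFMIS.

In the parallel static setting, Karp and Wigderson [KW85] placed MIS in NC. Luby [Lub86] and Alon, Babai and Itai [ABI86] gave randomized algorithms with $O(\log n)$ rounds, and such a round takes constant time on a CRCW PRAM. Blelloch, Fineman and Shun [BFS12] showed that the R-LFMIS itself takes polylogarithmically many rounds, and Fischer and Noever [FN20] proved the tight bound $\Theta(\log n)$. Ghaffari and Uitto [GU19] reached $\tilde O(\sqrt{\log n})$ rounds in the massively parallel model, where local computation is free. For the PRAM, we know of no earlier $o(\log n)$ bound on general graphs, even with polynomially many processors.

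In the dynamic setting, Chechik and Zhang [CZ19] and Behnezhad et al. [BDHSS19] maintain the R-LFMIS in polylogarithmic expected time per update. Blelloch, Brady, Dhulipala, Fineman and Lo [BBDFL26] gave the first theoretically efficient parallel batch-dynamic algorithm. In the binary fork-join model, it has $O(b\log^3 n)$ expected work and $O(\log^5 n)$ depth, or $O(\log^2 n)$ depth with one more logarithmic factor of work. Its depth analysis rests on the $O(\log n)$ dependence depth of the R-LFMIS.

All of these PRAM and fork-join bounds pay for a logarithmic number of dependent rounds. We show that this is avoidable, and we find the exact limit. Our results are for the CRCW PRAM.

**Theorem 1.** An MIS of a graph with $n$ vertices and $m$ edges can be computed in $O(\log n/\log\log n)$ depth whp and $O(n+m)$ expected work.

**Theorem 2.** The R-LFMIS can be computed in $O(\log n/\log\log n)$ depth whp and $(n+m)\,2^{O(\log^{3/8}n)}$ expected work.

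**Theorem 3.** The R-LFMIS can be maintained against an oblivious adversary so that a batch of $b$ edge updates takes $O(\log n/\log\log n)$ depth whp and $b\cdot2^{O(\log^{3/4}n)}$ expected work.

**Theorem 4.** Every algorithm with polynomially many processors that outputs an MIS with probability at least $2/3$ needs $\Omega(\log n/\log\log n)$ depth. The same holds for processing a batch of $n^{\Omega(1)}$ updates.

Theorem 1 is thus optimal in work and depth simultaneously. Theorem 3 does more work than [BBDFL26] in exchange for optimal depth. All algorithms are always correct; randomness affects only their cost and which MIS they find.

The same depth follows for maximal matching and $(\Delta+1)$-coloring with polynomial work, by the standard reductions [Lub86]. It also follows for the Pivot algorithm for correlation clustering [ACN08], with the work of Theorem 2.

## 2 Technical Overview

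**Challenge: dependence chains are long.** The usual parallel greedy algorithm advances along a chain of dependencies by a constant number of vertices per round. We need to advance by $\log\log n$ vertices per constant-time round, on average.

**Challenge: neighborhoods are large.** A function of $\log^{\delta}n$ bits can be evaluated in constant time by trying all of its inputs. But a ball of radius $\log\log n$ may contain the whole graph. We must instead guess a small certificate inside the ball, and show that enough vertices have one.

**Challenge: certificates must be located.** Checking a certificate involves following a path of about $\log\log n$ pointers, which we cannot do in constant time. We must follow the pointers before we know which ones will matter.

### 2.1 Our approach

(1) We use the recursion of Nguyen and Onak [NO08], in which a vertex asks about its earlier neighbors in order until it finds one in the MIS. Yoshida, Yamamoto and Ito [YYI09] bounded the expected number of recursion paths, and Dalirrooyfard, Makarychev and Mitrović [DMM26] gave a short proof that tracks partially revealed paths. The influence analysis of [BBDFL26] similarly shows that uncertainty does not grow in expectation. We build on these arguments to bound the count when a path of length $k$ has weight $1.01^k$.

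(2) Removing all recursion subtrees of weight at most $x$ divides every remaining weight by $x$. This is a weighted form of the rake operation of tree contraction [MR85].

(3) A vertex of weight at most $Q\approx\log^{1/8}n$ has a certificate of size $O(Q)$. A *round* checks all possible certificates at once, so $O(\log n/\log Q)$ rounds suffice.

(4) We group rounds into *phases*, as in [GU19]. At the start of a phase, each vertex keeps only its first $\Lambda\approx2^{\log^{1/4}n}$ unresolved neighbors, and we locate every possible certificate among these. By (2), this restriction still lets a phase divide all weights by $\Lambda$.

(5) For Theorem 1, we first run $\sqrt{\log n}$ rounds of Luby's algorithm. The remaining graph is small enough to pay for the guessing.

(6) For Theorem 3, we mark the vertices whose recursion touches an update and make a single static call on them.

## 3 Preliminaries

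**Parallel model.** We use the arbitrary-write CRCW PRAM with $O(\log n)$-bit words, unit-cost arithmetic and random words. *Depth* is the number of steps, and *work* is the number of operations. In the binary fork-join model, forking $n$ threads already takes depth $\log n$, so sublogarithmic bounds do not arise there. A bound holds *whp* if, for every constant $c$, it holds with probability $1-n^{-c}$ for a suitable hidden constant. All parameters are functions of $n$, even when we run on a smaller subgraph. The input is an array of edges.

**Parallel primitives.** For an array of length $N\le n^{O(1)}$ we use two published results.

- *Prefix sums* take $O(\log n/\log\log n)$ depth and $O(N)$ work [CV89].
- *Compaction* moves the $j$th occupied cell to a position at most $2j$, preserving order. It takes $O(\log\log n)$ depth and $O(N)$ work, using the consistent approximate prefix sums of Goldberg and Zwick [GZ95].

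These let us *sort* $N$ items with $O(\log n)$-bit keys in $O(\log n/\log\log n)$ depth and $N\,2^{O(\log^{3/8}n)}$ work. We use radix sort with digits of $\lceil\log^{3/8}n\rceil$ bits. A pass writes the item in position $j$ with digit $a$ to cell $(a,j)$ and compacts. After $O(\log^{5/8}n)$ passes, one prefix sum closes the gaps.

**LFMIS.** Let $\pi(v)\in[n]$ be the position of $v$, and let $M$ be the LFMIS. It is the unique independent set in which every nonmember has an earlier neighbor that is a member. The *eliminator* of $v\notin M$ is its earliest neighbor in $M$. The *elimination time* $e(v)$ is the position of the eliminator if $v\notin M$, and is $\pi(v)$ if $v\in M$. Before greedy step $i$, a vertex $v$ is *alive* if $e(v)\ge i$ and *unseen* if $\pi(v)\ge i$. Alive vertices are unseen.

**Lemma 3.1** ([BFS12])**.** For random $\pi$, whp for every $i$, the graph induced by the vertices alive before step $i$ has maximum degree $O(n\log n/i)$.

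**Query paths.** A neighbor $u$ of $v$ is a *child* of $v$ if $\pi(u)\le e(v)$. We then call $u\to v$ an *arc* and $v$ a *parent* of $u$. The children of $v\in M$ are all of its earlier neighbors. The children of $v\notin M$ are its neighbors up to and including its eliminator. In both cases they form a prefix of the earlier neighbors in $\pi$ order. A *query path* of length $k\ge1$ is a path of $k$ arcs.

## 4 Path Analysis of MIS

| Symbol | Meaning |
|---|---|
| $A[z]$ | the alive vertex $z$ together with its alive neighbors |
| $d(z)$ | the size of $A[z]$ |
| $\gamma,\ \kappa$ | the constants $1.01$ and $1.07$ |
| $Z$ | the sum of $\gamma^{\text{length}}$ over all query paths |

We reveal $\pi$ one step at a time. Step $i$ chooses each of the $n-i+1$ unseen vertices with equal probability. To show that a quantity does not grow in expectation, it therefore suffices to show that its changes, summed over all choices, are at most zero.

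Fix a set $P$ of ordered pairs of distinct vertices. We track a collection of *pending* paths, initially $P$. Each ends in a pair $(y,z)$ with $y$ unseen and $z$ alive, and evolves as follows.

- If $y$ is chosen, the path is *completed*. It is replaced by its extensions $(\dots,y,z,w)$, one for each neighbor $w$ of $z$ that is alive after this step.
- If another vertex of $A[z]$ is chosen, the path disappears.
- Otherwise it remains pending.

The completed paths are exactly the sequences $v_0,\dots,v_k$ with $(v_0,v_1)\in P$, $\pi(v_0)\le e(v_1)$, and arcs $v_1\to\dots\to v_k$. Such a path is completed at step $\pi(v_{k-1})$. If $P$ consists of all ordered adjacent pairs, these are the query paths.

The first lemma is the known counting argument [YYI09, DMM26], in the form needed for Section 7.

**Lemma 4.1.** The expected number of paths completed at step $i$ is at most $|P|/(n-i+1)$.

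*Proof.* At least $d(z)$ choices remove a pending path ending in $(y,z)$. Only the choice $y$ creates extensions, and it creates at most $d(z)-1$. So the expected number of pending paths never exceeds $|P|$. Each is completed at step $i$ with probability $1/(n-i+1)$. ∎

To afford an extra factor $\gamma$ per arc, we need a gain at every extension. If the neighbors of $z$ have many neighbors outside $A[z]$, then $d(z)$ falls quickly. If they do not, then either their degrees are smaller, or they have almost the same neighborhood as $z$ and tend to die with it. The next potential captures all three effects.

**Lemma 4.2.** $\mathbb E[Z]\le5m\sqrt n$.

*Proof.* Let $P$ consist of all ordered adjacent pairs. For alive $y$ and $z$, let $J(y,z)=|A[y]\cap A[z]|/|A[y]\cup A[z]|$. Define

$$
g(y,z)=\begin{cases}\sqrt{d(z)}&\text{if $y$ is not alive,}\\[2pt]
\kappa\sqrt{d(z)}\,\bigl(1-J(y,z)/10\bigr)&\text{if $y$ is alive.}\end{cases}
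$$

A pending path of length $k$ ending in $(y,z)$ has value $\gamma^kg(y,z)$. A completed path of length $k$ has value $\gamma^k/2$. The total value starts at no more than $2m\gamma\kappa\sqrt n$ and ends at $Z/2$. Since $4\gamma\kappa<5$, it suffices to show that the total is a supermartingale.

Fix one pending path, and divide all values by its $\gamma^k$. Write $A=A[z]$ and $d=|A|$. For $w\in A$ put $b_w=|A[w]\setminus A|/d$, and let $B=\sum_{w\in A}b_w$. Note that $d(w)\le d(1+b_w)$.

Choosing a vertex other than $y$ that is not alive changes nothing. Choosing an alive $u\notin A$ removes $S_u=A[u]\cap A$ from $A$, leaving $d_u=d-|S_u|$ vertices. Double counting and concavity give

$$
\sum_u|S_u|=dB,\qquad \sum_u\bigl(\sqrt d-\sqrt{d_u}\bigr)\ge\tfrac12\sqrt d\,B,\tag{1}
$$

where both sums range over alive $u\notin A$.

*Case 1: $y$ is not alive.* The choices in $A$ contribute $-d\sqrt d$. By (1), the alive choices outside $A$ contribute at most $-\sqrt d\,B/2$. The choice $y$ leaves the alive set unchanged and contributes

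$$-\sqrt d+\tfrac12+\gamma\sum_{w\in A\setminus\{z\}}g(z,w).$$

It is therefore enough to show that $\gamma\,g(z,w)\le\sqrt d\,(1+b_w/2)$ for each such $w$.

Let $b=b_w$ and $c=|A[w]\cap A|/d\le1$. Then

$$\frac{g(z,w)}{\sqrt d}=\kappa\sqrt{b+c}\,\Bigl(1-\frac{c}{10(1+b)}\Bigr).$$

This increases with $c$ on $(0,1]$, since its logarithmic derivative is at least $\frac1{2(1+b)}-\frac1{9(1+b)}$. Set $x=\sqrt{1+b}$. Taking $c=1$ and using $1/x\ge2-x$, we bound it by $\kappa(x-0.1/x)\le\kappa(1.1x-0.2)$. Finally,

$$\gamma\kappa\,(1.1x-0.2)\le\tfrac12(1+x^2)=1+b/2.$$

This quadratic inequality holds for every $x$, because $(1.1\gamma\kappa)^2<1.42<1+0.4\gamma\kappa$.

*Case 2: $y$ is alive.* Then $y\in A$. Let $C=A[y]\cap A$, $F=A[y]\cup A$ and $J=|C|/|F|$.

Each of the $d$ choices in $A$ removes the pending path. Since $dJ\le|C|$, these removals contribute at most $-\kappa\sqrt d\,(d-|C|/10)$.

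The choice $y$ also completes the path and eliminates all of $C$, including $z$. It adds at most

$$\tfrac12+\gamma\sqrt d\sum_{w\in A\setminus C}\sqrt{1+b_w}.$$

Now consider an alive $u\notin A$. Let $J_u$ be the new value of $J$, with $J_u=0$ if $u$ eliminates $y$. As $\kappa\ge1$, the new value of the path is at most $\kappa\sqrt{d_u}(1-J_u/10)$. So the change is at most

$$\kappa\Bigl(-0.9\bigl(\sqrt d-\sqrt{d_u}\bigr)+\sqrt d\,(J-J_u)/10\Bigr).$$

If $y$ survives, then $J-J_u\le|S_u|/d$. At most $|F|$ choices eliminate $y$, and each has $J-J_u=J$. Hence $\sum_u(J-J_u)\le B+|C|$. By (1), these choices contribute at most $\kappa\sqrt d\,(-0.35B+|C|/10)$.

Adding the three parts and dividing by $\sqrt d$ leaves at most

$$
\Bigl(\tfrac12-0.8\,\kappa|C|\Bigr)+\sum_{w\in A\setminus C}\Bigl(\gamma\sqrt{1+b_w}-\kappa(1+0.35\,b_w)\Bigr).
$$

The first term is negative because $z\in C$. By the AM-GM inequality, $1+0.35b=0.65+0.35(1+b)\ge0.95\sqrt{1+b}$. Since $0.95\kappa>\gamma$, the other terms are negative too. ∎

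**Corollary 4.3.** Whp, $Z\le n^{O(1)}$, and hence every query path has length $O(\log n)$.

*Proof.* Apply Markov's inequality. A path of length $k$ forces $Z\ge\gamma^k$. ∎

### 4.1 Connecting path analysis to pruning

For a set $U$ of vertices and $v\in U$, define the *weight*

$$w_U(v)=\max\Bigl\{1,\ \gamma\sum_{u\in U,\ u\to v}w_U(u)\Bigr\}.$$

Equivalently, $w_U(v)$ is the sum of $\gamma^k$ over the maximal paths that descend from $v$ through children in $U$, where $k\ge0$ is the length of the path. In particular, $w_V(v)\le1+Z$.

**Lemma 4.4.** At most $100\,w_U(v)$ vertices lie on paths that descend from $v$ within $U$.

*Proof.* Each such vertex lies on a maximal path, and a path of length $k$ has $k+1\le100\gamma^k$ vertices. ∎

**Lemma 4.5.** Let $U'\subseteq U$, and let $L\subseteq U$ contain every child in $U$ of each of its members. If $w_U(v)>x$ for all $v\in L\cap U'$, then $w_{U'}(v)\le w_U(v)/x$ for all $v\in L\cap U'$.

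*Proof.* Use induction on $\pi(v)$. The first term of the maximum defining $w_{U'}(v)$ is $1<w_U(v)/x$. The second is at most $w_U(v)/x$, by the hypothesis for the children of $v$ in $U'$. ∎

## 5 Algorithm

Set $Q=\lceil\log^{1/8}n\rceil$, $q=100Q$ and $\Lambda=2^{\lceil\log^{1/4}n\rceil}$. The algorithm is deterministic once $\pi$ is given. It never computes weights or arcs.

### 5.1 Data Structures

We keep an output set $I$ and the set $U=V\setminus(I\cup N(I))$ of *unresolved* vertices. Each vertex stores its earlier neighbors, sorted by $\pi$.

**Ports.** At the start of a phase, each $v\in U$ compacts the list of its unresolved earlier neighbors and keeps the first $2\Lambda$ cells. These cells are its *ports*, and they stay fixed for the phase. They contain its first $\Lambda$ unresolved earlier neighbors, or all of them if there are fewer. We call $v$ *complete* if its ports contain all of its unresolved earlier neighbors.

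**Candidates.** A *candidate* for $v$ is a list $x_1=v,x_2,\dots,x_r$ with $r\le q$. Each $x_j$ with $j>1$ must be reached from some $x_i$ with $i<j$ by following two ports in succession. A candidate is *valid* for the current $U$ if:

- **(a)** every $x_j$ is complete and lies in $U$; and
- **(b)** every $y\in U$ in a port of some $x_j$ has some $x_k$ in one of its own ports.

### 5.2 Algorithm

```
FastLFMIS(G, π):
  sort each vertex's earlier neighbors by π
  I ← ∅;  U ← V
  while U ≠ ∅:                            // one phase
    build the ports from U
    parfor v ∈ U: list all candidates for v
    repeat ⌈log Λ / log Q⌉ times:         // one round
      T ← {v ∈ U : some candidate for v is valid}
      I ← I ∪ T;  U ← U \ (T ∪ N(T))
  return I
```

Afterwards, one more compaction of each sorted list finds every eliminator.

### 5.3 Correctness

**Lemma 5.1.** At all times $I\subseteq M$, and every neighbor in $M$ of an unresolved vertex is unresolved.

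*Proof.* The first claim implies the second. Indeed, if $I\subseteq M$, then a resolved vertex of $M$ lies in $I$, so all of its neighbors are resolved.

Assume both claims before a round, and consider a valid candidate. Suppose some entry is not in $M$, and let $x_j$ be the earliest such entry in $\pi$. Its eliminator $y$ is unresolved, and so was unresolved when the phase began. Since $x_j$ is complete, $y$ is in one of its ports. By (b), some $x_k$ is an earlier neighbor of $y\in M$. Thus $x_k\notin M$ and $x_k$ precedes $x_j$, a contradiction. Hence $T\subseteq M$. ∎

When $U$ is empty, $I$ is a maximal independent subset of $M$, so $I=M$.

## 6 Efficiency

### 6.1 Depth

Let $U_0$ be the unresolved set at the start of a phase, and let $L=\{v\in U_0:w_{U_0}(v)\le\Lambda\}$. The set $L$ contains every child in $U_0$ of each of its members.

A vertex of $L$ has at most $\Lambda$ children in $U_0$. They form a prefix of its unresolved earlier neighbors, so they all lie in its ports. In particular, every vertex of $L\cap M$ is complete.

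**Lemma 6.1.** A round resolves every $v\in L\cap U$ with $w_U(v)\le Q$.

*Proof.* First let $v\in M$. Build a list starting from $v$ as follows. For each entry $x$ and each unresolved earlier neighbor $y$ of $x$, add the eliminator of $y$ if it is not yet listed.

All entries lie in $M$. So each such $y$ is a child of $x$ and lies outside $M$. Its eliminator is a child of $y$, and is unresolved by Lemma 5.1. All these vertices therefore descend from $v$ within $U$ and lie in $L$.

By Lemma 4.4, the list has at most $q$ entries. By the remarks above, it is a candidate and satisfies (a) and (b). Hence $v\in T$.

If $v\notin M$, its eliminator is a child in $L\cap U\cap M$ of smaller weight. That child joins $T$, which resolves $v$. ∎

**Lemma 6.2.** A phase resolves all of $L$. The algorithm ends after at most $1+\log(1+Z)/\log\Lambda$ phases, and after at most $n$.

*Proof.* By Lemmas 6.1 and 4.5, each round divides the weights of the surviving vertices of $L$ by at least $Q$. A vertex of $L$ that survives $s$ rounds must then have begun the phase with weight more than $Q^s$. A phase has enough rounds that $Q^s\ge\Lambda$, so none survives.

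Now apply Lemma 4.5 to whole phases, with $x=\Lambda$ and all of $U_0$ as the closed set. A vertex that survives $t$ phases has $\Lambda^t<w_V(v)\le1+Z$. Finally, the earliest unresolved vertex has weight $1$, so every phase resolves at least one vertex. ∎

**Lemma 6.3.** For every order $\pi$, FastLFMIS has depth $O\bigl((\log n+\log(1+Z))/\log\log n\bigr)$. Each step uses $2^{O(\log^{3/8}n)}$ processors per vertex and edge.

*Proof.* A candidate is described by at most $q$ triples, each consisting of a list index and two port numbers. The number of descriptions per vertex is at most

$$\bigl(q(2\Lambda)^2+1\bigr)^q=2^{O(\log^{3/8}n)}.$$

At the start of a phase, one processor per description follows the ports sequentially and records the vertices. It discards the description if it meets an empty port. This takes $O(q)$ steps.

In a round, validity is a formula of constant depth over the pairs $(j,\text{port})$ and $(k,\text{port})$. With $q^2(2\Lambda)^2$ processors per candidate, concurrent writes evaluate it in $O(1)$ steps. Updating $I$ and $U$ also takes $O(1)$ steps. Including the compactions, a phase therefore has depth

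$$O\Bigl(\log\log n+q+\frac{\log\Lambda}{\log Q}\Bigr)=O\Bigl(\frac{\log\Lambda}{\log\log n}\Bigr).$$

Multiply by the number of phases from Lemma 6.2, and add the initial sort. ∎

*Proof of Theorem 2.* The depth follows from Lemma 6.3 and Corollary 4.3. By Jensen's inequality and Lemma 4.2, $\mathbb E[\log(1+Z)]=O(\log n)$, which gives the expected work. ∎

To draw the order itself, we use random $O(\log n)$-bit keys. Ties have probability $n^{-c}$ for any chosen $c$. Since the work is polynomial for every order, ties do not affect the bounds.

### 6.2 Work

In a *Luby round*, the vertices draw fresh random keys, every local minimum joins the independent set, and these vertices and their neighbors are deleted. With distinct keys, this deletes at least half of the edges in expectation [MRSZ11]. Allowing for ties, at most a $3/4$ fraction remains in expectation.

*Proof of Theorem 1.* Run $\lceil\sqrt{\log n}\rceil$ Luby rounds on the edge array, compacting the array after each round.

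The edges carry out all vertex operations. Each vertex elects one incident edge by a concurrent write, and that edge then draws its key. Each edge flags its endpoint with the larger key. The unflagged endpoints join, and the edges notify their neighbors. A round and its compaction take $O(\log\log n)$ depth, and work linear in the current number of edges. In total, this stage has $o(\log n/\log\log n)$ depth and $O(n+m)$ expected work.

Add all remaining isolated vertices to the independent set. The rest of the graph has $m'$ edges and at most $2m'$ vertices, where $\mathbb E[m']\le(3/4)^{\sqrt{\log n}}m$. Renumber it using prefix sums, and apply Theorem 2 with a fresh order. The depth is $O(\log n/\log\log n)$ whp. The expected work of this call is

$$m\,(3/4)^{\sqrt{\log n}}\;2^{O(\log^{3/8}n)}=O(m).\qquad∎$$

## 7 Batch-Dynamic MIS

The graph starts empty, $\pi$ is drawn once, and the batches are chosen independently of $\pi$. A batch of $b$ updates turns $G$ into $G'$. Primes denote quantities in $G'$.

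### 7.1 Data Structures

Let $r=\lceil\log^{3/8}n\rceil$ and $K=2^r$.

**Sets.** We store sets of $O(\log n)$-bit tuples in tries of branching factor $2^{\lceil\log^{3/4}n\rceil}$. The tries occupy a polynomial address space that is initially zero. Each node holds one bit saying whether its subtree is nonempty.

A batch of changes is applied bottom-up. To list the tuples with given prefixes, we descend level by level and compact after each level. Either operation has depth $O(\log^{1/4}n\log\log n)$, and work $2^{O(\log^{3/4}n)}$ per request and per listed tuple.

**Edges.** We store $e(v)$ for every $v$. As in [BDHSS19, BBDFL26], we group edges by elimination time. The *key* of an edge $uv$ is $\min(e(u),e(v))$, and each endpoint stores the edge in bucket $\lfloor\log_2\text{key}\rfloor$.

The operation $\mathrm{Scan}(v,t)$ lists the edges at $v$ with key at least $t$. It reads only edges with key above $t/2$. By Lemma 3.1, there are $O(n\log n/t)$ of these whp.

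**Shortcuts.** An arc $u\to v$ is *short* if $\pi(v)\le K\,e(u)$, and *long* otherwise. We store the short arcs at both endpoints. For each $u$, we also store the set $R(u)$ of other vertices reachable from $u$ by at most $r$ short arcs.

**Lemma 7.1.** A query path has at most $2\log n/\log K$ long arcs. Whp, every vertex is incident to $O(K\log n)$ short arcs.

*Proof.* Along a query path, $e(v_0)\le\pi(v_0)\le e(v_1)\le\pi(v_1)\le\cdots$. A long arc $v_j\to v_{j+1}$ gives an interval $[e(v_j),\pi(v_{j+1})]$ whose endpoints differ by a factor more than $K$. The intervals with even $j$ have disjoint interiors, as do those with odd $j$. This proves the first claim.

For the second, consider a vertex alive before step $i$. We claim that whp it has $O(K\log n)$ neighbors that are alive then and have position at most $Ki$. If $Ki\ge n/2$, this is Lemma 3.1. Otherwise, condition on the first $i-1$ steps. Its $O(n\log n/i)$ alive neighbors receive uniformly random remaining positions, and a Chernoff bound for sampling without replacement gives the claim.

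Apply the claim with $i=e(u)$ for the short arcs leaving $u$, and with $i=\lceil\pi(v)/K\rceil$ for those entering $v$. ∎

Thus, whp, a search of radius $r$ along short arcs visits $2^{O(\log^{3/4}n)}$ vertices, in either direction.

### 7.2 Algorithm

A vertex $v$ is a *seed* if some updated edge $uv$ has $\pi(u)\le e(v)$. Let $D$ be the set of vertices reachable from seeds by arcs of $G$, including the seeds. We call these vertices *dirty* and all others *clean*.

1. **Mark.** Mark the seeds. In each subsequent iteration, every newly marked $u$ marks its parents and all of $R(u)$. It finds its parents with $\mathrm{Scan}(u,e(u))$. When no new vertex is marked, the marked set is $D$.

2. **Recompute.** Let $X$ consist of $D$ and the clean vertices of $M$ adjacent to $D$ in $G'$. Build $H=G'[X]$ from the batch and from $\mathrm{Scan}(v,e(v))$ for $v\in D$. Run FastLFMIS on $H$ with order $\pi$, obtaining $e'(v)$ for all $v\in D$.

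3. **Repair.**
   - For $v\in D$, call $\mathrm{Scan}(v,\min(e(v),e'(v)))$ and move the listed edges to their new buckets. Apply the batch.
   - Delete the short arcs at dirty vertices. Find the new ones by calling $\mathrm{Scan}(v,e'(v)/K)$ on the updated buckets.
   - Recompute $R(u)$ for every $u$ that reaches $D$ by at most $r$ short arcs in $G$ or in $G'$. These vertices and their new sets are found by breadth-first search.

### 7.3 Correctness

For $v\in D$, let $\tau(v)$ be the least position of a vertex $u$ that either is a dirty child of $v$ or makes $v$ a seed.

**Lemma 7.2.** If $v$ is clean, then $e'(v)=e(v)$. If $v$ is dirty, then $\min(e(v),e'(v))\ge\tau(v)$.

*Proof.* Use induction on $\pi(v)$. A clean $v$ has the same neighbors at positions up to $e(v)$ in both graphs. They are its children, so they are clean and keep their membership in the MIS. Hence $e'(v)=e(v)$.

For dirty $v$, we have $\tau(v)\le e(v)$ by definition. Its neighbors at positions below $\tau(v)$ are the same in both graphs. They are clean and lie outside $M$, hence outside $M'$. So $e'(v)\ge\tau(v)$. ∎

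**Lemma 7.3.** Step 2 computes $e'$ on $D$, and every arc of $H$ is an arc of $G'$. Step 3 restores all data structures.

*Proof.* First we check that Step 2 finds every edge of $H$. Inserted edges are in the batch. An old edge between two dirty vertices is listed by an endpoint with the smaller elimination time. An old edge from a dirty $v$ to $u\in M$ has key $e(v)$, because $e(v)\le\pi(u)=e(u)$. The clean vertices of $X$ lie in $M'$, so they span no edges.

The set $X$ contains every $M'$-neighbor of a dirty vertex, and its clean vertices lie in $M'$. Therefore $M'\cap X$ is the LFMIS of $H$, with the same elimination times as in $G'$. This proves the first sentence.

Suppose the key of an old edge changes. If it decreases, the new key is $e'(x)$ for a dirty endpoint $x$. If it increases, the old key is $e(x)$ for a dirty endpoint $x$. In both cases, the first scan of Step 3 at $x$ lists the edge.

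An updated edge with two clean endpoints is an arc in neither graph, since otherwise its head would be a seed. So only arcs at dirty vertices can appear, disappear or change type. A short arc of $G'$ at $v$ has key at least $e'(v)/K$, so the second scan finds it. Finally, if $R(u)$ changes, then some path of at most $r$ short arcs from $u$, in $G$ or in $G'$, uses a changed arc. That path reaches $D$. ∎

### 7.4 Efficiency

*Proof of Theorem 3.* Both $G$ and $G'$ are independent of $\pi$, so Lemma 3.1, Corollary 4.3 and Lemma 7.1 apply to each. Assume that their conclusions hold. In the remaining event the work is polynomial, which contributes negligibly to the expectation.

**Depth.** Every dirty vertex is reached from a seed by a path of $O(\log n)$ arcs, of which $O(\log n/r)$ are long. One iteration of Step 1 crosses a long arc or up to $r$ consecutive short arcs. So Step 1 has $O(\log n/r)=O(\log^{5/8}n)$ iterations. Step 3 performs $O(r)$ successive set operations. Together these have depth $O(\log^{7/8}n\log\log n)$.

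By Lemma 7.3, the value of $Z$ for $H$ is at most its value for $G'$, which is polynomial. By Lemma 6.3, Step 2 has depth $O(\log n/\log\log n)$.

**Work.** By Lemma 7.2, the scans at a dirty vertex $v$ read $O(Kn\log n/\tau(v))$ edges. The graph $H$ consists of dirty vertices, scanned edges and batch edges with their endpoints. Lemmas 6.3 and 7.1 then bound the total work by

$$2^{O(\log^{3/4}n)}\Bigl(b+\sum_{v\in D}\frac n{\tau(v)}\Bigr).$$

Apply Lemma 4.1 to $G$, with $P$ containing both orientations of every updated edge. By induction on $\pi$, each dirty $v$ is the last vertex of a path completed at step $\tau(v)$. Therefore

$$\mathbb E\Bigl[\sum_{v\in D}\frac n{\tau(v)}\Bigr]\le\sum_{i=1}^n\frac{2b}{n-i+1}\cdot\frac ni=O(b\log n).\qquad∎$$

## 8 Lower Bound

Beame and Håstad [BH89] proved that the parity of $k$ bits requires depth $\Omega(\log k/\log\log k)$ on a CRCW PRAM with polynomially many processors, even a nonuniform one. The bound extends to randomized algorithms with error $1/3$ in the standard way. Fix $O(k)$ random strings such that at least 60% of them are correct on every input, and combine the answers by a constant-depth approximate majority [AB84].

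The reduction uses the elementary fact that a maximal matching of a clique reveals the parity of its size. We pad the graph so that its degrees and array layout reveal nothing.

*Proof of Theorem 4.* Let $x\in\{0,1\}^k$. Create a *main* vertex for each pair $\{i,j\}\subseteq[k]$, and call it *active* if $x_i=x_j=1$.

For every two main vertices $s,t$ that share an index, create two new *dummy* vertices $s'\in D_1$ and $t'\in D_2$. If $s$ and $t$ are both active, add the edges $st$ and $s't'$. Otherwise add $ss'$ and $tt'$. Finally, make each of $D_1$ and $D_2$ a clique.

The graph has $O(k^3)$ vertices, and all degrees are independent of $x$. Each entry of its edge array or adjacency arrays depends on at most three bits. So it can be written in constant depth.

Take any MIS. Its active main vertices form a matching on $\{i:x_i=1\}$. A pair of unmatched indices in this set is an active vertex outside the MIS, and has no main neighbor in the MIS. It must therefore have a dummy neighbor in the MIS.

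The MIS contains at most two dummies, and each dummy has at most one main neighbor. So there are at most two such pairs, and hence at most two unmatched indices. The parity of $x$ is odd exactly when one index is unmatched, which can be tested in constant depth. This gives the static bound.

For the dynamic bound, insert the whole graph in one batch. Choosing $k$ to be a small enough power of $n$, and padding with isolated vertices, covers any batch size $n^{\Omega(1)}$. ∎

## 9 Conclusion

The randomized depth of MIS on a CRCW PRAM with polynomially many processors is $\Theta(\log n/\log\log n)$, and it is attained with linear expected work. The same depth suffices to compute the R-LFMIS and to maintain it under batch updates.

Two questions remain. FastLFMIS is deterministic for any order with polynomial $Z$, but we do not know how to find such an order deterministically in this depth. We also do not know whether a batch-dynamic algorithm can combine optimal depth with polylogarithmic work per update.
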